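# THE CLASSIFICATION OF TRACIAL GENERALIZED BROWNIAN MOTIONS

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that a function on pair partitions of at most exponential growth defines a tracial generalized Brownian motion if and only if it comes from a contractive, cyclic solution of the Yang–Baxter equation over a tracial von Neumann algebra. Those Brownian motions which live on the full Fock space with a deformed scalar product are determined explicitly: they are the $q$-Gaussians, the parabosons, the parafermions, and one new family. Hence the $q$-relations are the only continuous interpolation of this kind between bosons and fermions. We also characterize them, among all normalized tracial Brownian motions, by a single identity between two moments.

## 1. Introduction

In this paper we describe all generalized Brownian motions whose state is a trace, and we list those among them which live on the full Fock space.

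The notion is due to Bożejko and Speicher [BSp3]. One has self-adjoint fields $\omega(f)$, linear in $f$, whose odd moments vanish and whose even moments are

$$\rho_t[\omega(f_1)\cdots\omega(f_{2r})]=\sum_{\mathcal V\in\mathcal P_2(1,\dots,2r)}t(\mathcal V)\prod_{(k,l)\in\mathcal V}\langle f_k,f_l\rangle \tag{1}$$

for some function $t$ on 2-partitions. The basic example is $\hat t_q(\mathcal V)=q^{\mathrm{cr}(\mathcal V)}$, where $\mathrm{cr}$ counts crossings. For $-1\le q\le1$ it leads from the fermionic to the bosonic relations [BSp1, Gre]. The main problem posed in [BSp3] is to decide for which $t$ the functional $\rho_t$ is positive, and to express this through some algebraic structure.

Guţă and Maassen [GM] translated positivity into positivity on a $*$-semigroup of broken pair partitions, or equivalently into an infinite tower of representations of the symmetric groups with intertwiners. Examples have come from separate constructions, see [BSp3, BG, ACJ]. The most flexible one starts from a self-adjoint contraction $T$ which solves the Yang–Baxter equation [BSp2]. Kumar and Wirth [KW] extended it to bimodules over a von Neumann algebra.

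Our first result (Theorem 1) is that, for traces, this last construction gives everything. The infinitely many inequalities which express positivity are thus replaced by algebraic identities for one operator and the inequality $\|T\|\le1$. The coefficient algebra cannot be omitted: already the example of [BSp3] needs it (Theorem 2). We obtain in particular a description of all rotation invariant sequences in tracial von Neumann algebras. For commuting variables this is Freedman's theorem [Fre], and for invariance under quantum rotations it is due to Curran [Cur].

Our second result is an explicit list. It is remarked in [BSp3] that one can produce Brownian motions just by changing the scalar product of the full Fock space. This is the usual setting for particle statistics. We prove (Theorem 4) that the tracial ones are exactly

- the $q$-Gaussians,
- Green's parabosons and parafermions [Grn], and
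- a new one-parameter family, which joins the parafermions and parabosons of order two through the free case.

The third result (Theorem 5) is the inequality $t(xyabyxba)\ge t(abab)^4$, in which equality holds only for the $q$-Gaussians. It gives a necessary and sufficient condition for Gaussian random matrices to have a $q$-Gaussian limit.

Theorems 1 and 5 were suggested by the theory of graph limits [LS] and of quasi-random graphs [CGW]. All examples of [BSp1, BSp3] are tracial, and we make no claim about non-tracial states.

Sect. 2 sets up a calculus of words, and Sect. 3 contains the general representation theorem. In Sect. 4 we construct the new example, in Sect. 5 we prove that the list is complete, and Sect. 6 treats random matrices.

## 2. General theory of tracial functions on 2-partitions

Let $H$ be a real, separable, infinite dimensional Hilbert space. Scalar products are linear in the second argument. We consider functions $t$ on the set of all 2-partitions with $t(\emptyset)=1$, and the functional $\rho_t$ given by (1) on the free $*$-algebra of the $\omega(f)$, $f\in H$.

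**Definition.** We call $t$ *tracial* if $\rho_t$ is a tracial state. We call $t$ *normalized* if its value does not change when the pair $(2r+1,2r+2)$ is added to a 2-partition of $(1,\dots,2r)$.

As in [BSp3], $t$ is *multiplicative* if it factorizes whenever a subpartition fills an interval. A multiplicative function with $t(\{(1,2)\})=1$ is normalized.

A *word* is a finite sequence of letters in which no letter occurs more than twice. The letters occurring once are its *legs*; the others are *closed*. The names of closed letters are irrelevant, and in a product the closed letters of each factor are taken to be different from all other letters. A word without legs is a 2-partition, and a tracial $t$ is invariant under its rotations.

Let $W_I$ be the vector space spanned by the words with set of legs $I$. Reversal of words extends to an antilinear map $u\mapsto u^*$. On $W_I$ we put

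$$\langle u,v\rangle:=t(u^*v),\qquad \Theta(u):=xux\quad(x\text{ a new letter}).$$

These are, in another notation, the spaces used in [GM]. We write $u\equiv v$ if $\langle u-v,u-v\rangle=0$. Linear dependence is always meant modulo $\equiv$.

**Lemma 1.** *Let $t$ be tracial and normalized.*

*i) The form $\langle\ ,\ \rangle$ is positive.*

*ii) If $u\equiv0$, then $u^*\equiv0$, and $AuB\equiv0$ for all words $A,B$ for which the product is defined. Moreover $xx\equiv1$.*

*iii) We have $|t(\mathcal V)|\le1$ for all $\mathcal V$.*

*iv) $\Theta$ is symmetric, and*

$$\langle a_1\cdots a_k,\Theta(a_1\cdots a_k)\rangle=\langle x,\Theta^k(x)\rangle,\qquad \|\Theta(a_1\cdots a_k)\|^2=\langle xy,\Theta^k(xy)\rangle .$$

*v) Assume that, for every $k$, $\Theta(a_1\cdots a_k)\equiv D_k$, where $D_k$ is a linear combination of rearrangements of $a_1\cdots a_k$. Then every word is equivalent to a combination of rearrangements of its legs, and the $D_k$ determine $t$.*

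**Proof.** i) Replace the letters by fields of orthonormal vectors, and average each closed letter over its own set of $n$ such vectors. This turns $u,v$ into polynomials $u_n,v_n$ with $\rho_t[u_n^*v_n]=t(u^*v)+O(1/n)$.

ii) By rotation, $\|u^*\|=\|u\|$ and $\langle w,AuB\rangle=\langle A^*wB^*,u\rangle$. The last assertion is the normalization.

iii) For $x\notin I$, left multiplication by $x$ is an isometry $W_I\to W_{I\cup\{x\}}$. Its adjoint is again left multiplication by $x$. Every word arises from the empty word by such maps, so it has norm at most 1.

iv) In each identity the two sides are rotations of the same word.

v) Choose a closed letter whose two occurrences have minimal distance. No letter occurs twice between them, so by ii) we can remove it with the help of some $D_k$. Now iterate. ♦

## 3. Brownian motions given by Yang–Baxter operators

Let $N$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and let $\mathcal H$ be a normal Hilbert $N$-bimodule. We write $\mathcal H^n$ for the $n$-fold tensor power over $N$, with $\mathcal H^0=L^2(N)$. A vector $\zeta$ is *bounded* if $\|b\zeta\|$ and $\|\zeta b\|$ are at most a constant times $\|b\|_2$ for $b\in N$. Then $L(\zeta)\kappa=\zeta\otimes\kappa$ and $R(\zeta)\kappa=\kappa\otimes\zeta$ are bounded operators $\mathcal H^n\to\mathcal H^{n+1}$.

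**Definition.** A *Yang–Baxter system* consists of $N$ and $\mathcal H$ together with:

- an antiunitary involution $J$ of $\mathcal H$ with $J(b\zeta b')=b'^*(J\zeta)b^*$;
- a dense $J$-invariant sub-bimodule $\mathcal D$ of bounded vectors, and a vector $\xi=J\xi\in\mathcal D$;
- a self-adjoint bimodule map $T$ on $\mathcal H^2$ with $\|T\|\le1$ and $T_1T_2T_1=T_2T_1T_2$, where $T_i$ acts on the factors $i,i+1$.

We require that $T$ is *cyclic*: the form

$$\Lambda(\zeta_1,\zeta_2,\zeta_3,\zeta_4):=\langle J\zeta_2\otimes J\zeta_1,\,T(\zeta_3\otimes\zeta_4)\rangle$$

on $\mathcal D^4$ is invariant under cyclic permutations.

Such a system assigns to each word $w$ with $n$ legs a vector $[w]\in\mathcal H^n$. We put $[\emptyset]=1$ and

$$[xw]=\begin{cases}L(\xi)[w],&\text{if $x$ does not occur in $w$,}\\ L(\xi)^*T_1\cdots T_{m-1}[w],&\text{if $x$ is the $m$-th leg of $w$ from the left.}\end{cases}$$

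For words without legs we define $t_T(w):=\langle1,[w]\rangle$. Each crossing contributes one factor $T$, so that $t_{-T}=\hat t_{-1}\cdot t_T$.

**Examples.** 1) $N=\mathcal H=\mathbf C$, $\xi=1$ and $T=q$ give $\hat t_q$.

2) Let $\mathcal H=L^2(N)\otimes\mathbf C^k$, let $T$ be the flip of $\mathbf C^k\otimes\mathbf C^k$, and let $\xi=\sum A_i\otimes e_i$ with $A_i=A_i^*\in N$. This gives the Gaussian series $\sum g_i(f)A_i$, where the $g_i$ are independent classical Gaussian fields.

**Theorem 1.** *The following are equivalent.*

*a) $t$ is tracial, and $|t(\mathcal V)|\le C^{\#\mathcal V}$ for some constant $C$.*

*b) $t=t_T$ for some Yang–Baxter system.*

*In this case $t$ is multiplicative if and only if $[w]\in\mathbf C1$ for all words $w$ without legs.*

By Lemma 1, the growth condition is automatic for normalized functions. The implication b) ⇒ a) follows the lines of [BSp2, CL, KW], and we include it for completeness. The new part is the converse.

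**Proof of b) ⇒ a).** Clearly $|t_T(\mathcal V)|\le\|L(\xi)\|^{2\#\mathcal V}$.

We use the following theorem from [BSp2]. If $T_1,\dots,T_{n-1}$ are self-adjoint contractions on a Hilbert space which satisfy the braid relations, then $P_n=\sum_{\pi\in S_n}T_\pi\ge0$. Here $T_\pi$ is the product along a reduced expression of $\pi$.

Apply this to $\hat T=T\otimes\text{flip}$ on the powers of $\mathcal H\otimes H_{\mathbf C}$. Equip the algebraic direct sum of these powers with the form $\langle\,\cdot\,,P_n\,\cdot\,\rangle$, and put $\Omega=1\in L^2(N)$. The usual factorizations of $P_n$ show that $c^*(f)=L(\xi\otimes f)$ and $c'^*(f)=R(\xi\otimes f)$ have, on the $n$-th level, the adjoints

$$c(f)=L(\xi\otimes f)^*(1+\hat T_1+\dots+\hat T_1\cdots\hat T_{n-1}),$$
$$c'(f)=R(\xi\otimes f)^*(1+\hat T_{n-1}+\dots+\hat T_{n-1}\cdots\hat T_1).$$

So all these operators pass to the quotient by the null vectors. Expanding a product of the fields $\omega(f)=c^*(f)+c(f)$ gives (1) with $t=t_T$. Hence $\rho_t$ is a state.

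For orthonormal letters, apply $c^*$ at the rightmost occurrence of each letter of $w$, and $c$ at the other one. This turns $\Omega$ into $[w]$ tensored with the legs of $w$. Therefore

$$t_T(v^*w)=\langle[v],[w]\rangle\quad\text{if $v,w$ have the same legs in the same order.}\tag{2}$$

For the trace property we show that $\omega(f)$ commutes with $\omega'(g)=c'^*(g)+c'(g)$. The creation operators commute, hence so do their adjoints. On the $n$-th level,

$$[c(f),c'^*(g)]=\langle f,g\rangle\,L(\xi)^*T_1\cdots T_nR(\xi)\otimes1,$$
$$[c'(g),c^*(f)]=\langle f,g\rangle\,R(\xi)^*T_n\cdots T_1L(\xi)\otimes1 .\tag{3}$$

We need these two operators to be equal. For $n=0$ this follows from $J\xi=\xi$. For $n\ge1$ take $\zeta_i,\zeta_i'\in\mathcal D$ and define operators on $\mathcal H$ by

$$Q_i=R(\zeta_i')^*TL(\zeta_i),\qquad Q_i'=L(\zeta_i')^*TR(\zeta_i).$$

Up to the factor $\langle f,g\rangle$, the matrix elements of the two operators between $\zeta_1'\otimes\dots\otimes\zeta_n'$ and $\zeta_1\otimes\dots\otimes\zeta_n$ are

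$$\langle\xi,Q_1\cdots Q_n\xi\rangle\qquad\text{and}\qquad\langle\xi,Q_n'\cdots Q_1'\xi\rangle .\tag{4}$$

For $\kappa,\kappa'\in\mathcal D$, cyclicity gives

$$\langle\kappa',Q_i\kappa\rangle=\Lambda(J\zeta_i',J\kappa',\zeta_i,\kappa)=\Lambda(\kappa,J\zeta_i',J\kappa',\zeta_i)=\langle J\kappa,Q_i'J\kappa'\rangle .$$

Thus $Q_i'=JQ_i^*J$, and the two numbers in (4) agree. Since $\omega'(f)\Omega=\omega(f)\Omega$, we get for every polynomial $X$ in the fields

$$\langle\Omega,\omega(f)X\Omega\rangle=\langle\Omega,\omega'(f)X\Omega\rangle=\langle\Omega,X\omega(f)\Omega\rangle .\tag{5}$$

Finally, if $t$ is multiplicative, then (2) gives $\|[w]\|^2=|\langle1,[w]\rangle|^2$ for words without legs, so $[w]$ is a scalar. Conversely, if all these vectors are scalars, then $t(vw)=t(v)t(w)$ by (2). Any interval can be rotated to the end of the word, so $t$ is multiplicative. ♦

**Proof of a) ⇒ b).** The idea is to take as coefficients a second copy of the Brownian motion. It can absorb all pairs that we do not want to look at.

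*1) The von Neumann algebra.* In the GNS space we have

$$\|\omega(f_1)\cdots\omega(f_k)\|_2\le(2Ck)^{k/2}\prod\|f_i\| .$$

So the fields are essentially self-adjoint, and on polynomials any product of the unitaries $e^{i\omega(f)}$ is given by its absolutely convergent power series. The vacuum is therefore a cyclic trace vector for the von Neumann algebra $M$ which they generate. Thus $M$ has a faithful normal trace $\tau$, the fields lie in all $L^p(M)$ with $p<\infty$, and $\tau$ extends $\rho_t$. Orthogonal maps of $H$ induce $\tau$-preserving automorphisms. The polynomials in any set of fields are dense in the $L^2$-space of the algebra generated by this set.

Split an orthonormal basis of $H$ into $h_1,h_2,\dots$ and $e_1,e_2,\dots$. Let $N$ be generated by the $\omega(h_k)$, and put $\omega_i=\omega(e_i)$. For a finite set $I$, let $M_I$ be generated by $N$ and the $\omega_i$ with $i\in I$, and let $E_I$ be the conditional expectation onto $M_I$.

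A *monomial* is a product of some $\omega_i$ and of coefficients from $\bigcap_{p<\infty}L^p(N)$. For a sequence $\mathbf i=(i_1,\dots,i_n)$ of distinct indices, let $K_{\mathbf i}\subset L^2(M)$ be the closed span of the monomials $b_0\omega_{i_1}b_1\cdots\omega_{i_n}b_n$. By Hölder's inequality, coefficients $b_j\in N$ suffice.

*2) Absorption.* We claim:

> (A) Let $y$ be a monomial in which each index from $I$ occurs at most once, and let $\mathbf i$ be the sequence of those which do occur. Then $E_I(y)\in K_{\mathbf i}$.

By Hölder's inequality we may assume that the coefficients of $y$ lie in the algebra generated by finitely many $\omega(h_k)$. Let $j_1,\dots,j_l$ be the indices in $y$ which are not in $I$. Let $\alpha_m$ be the automorphism which exchanges $e_{j_\nu}$ with $h_{m+\nu}$ for $\nu=1,\dots,l$. For large $m$ we have $\alpha_m(y)\in K_{\mathbf i}$. For $z\in L^2(M_I)$ we have $\alpha_m(z)\to z$, because a dense set of such $z$ is eventually fixed. If in addition $z\perp K_{\mathbf i}$, then

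$$\langle z,y\rangle=\langle\alpha_m(z)-z,\alpha_m(y)\rangle\longrightarrow0 .$$

This proves (A).

*3) The bimodule.* For $b\in N$ put $\eta(b)=E_\emptyset(\omega_ib\omega_i)$, which does not depend on $i$. If the monomial $y$ does not contain $\omega_i$, then (A) gives $E_{\{i\}}(y)=E_\emptyset(y)$. Hence

$$\tau(y\,\omega_ib\,\omega_i)=\tau(y\,\eta(b)).\tag{6}$$

In particular $\tau(\eta(1)^n)=\tau(\omega_1^2\cdots\omega_n^2)\le C^n$. So $\|\eta(1)\|\le C$, and $\eta$ maps $N$ into $N$.

Put $\mathcal H=K_{(1)}$, $J\zeta=\zeta^*$, $\xi=\omega_1$ and $\mathcal D=\operatorname{span}N\xi N$. The vectors of $\mathcal D$ are bounded. For $\zeta\in\mathcal D$, let $\zeta^{i}$ be obtained by replacing $\omega_1$ with $\omega_i$. Applying (6) repeatedly, from the middle of the product outwards, shows that

$$U_{\mathbf i}(\zeta_1\otimes\dots\otimes\zeta_n):=\zeta_1^{i_1}\cdots\zeta_n^{i_n}$$

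defines an isometric bimodule map of $\mathcal H^n$ onto $K_{\mathbf i}$. The operators $U_{\mathbf j}^*U_{\mathbf i}$ do not change if the indices are renamed.

*4) The operator $T$.* Put $T:=U_{(2,1)}^*U_{(1,2)}$. This is a contractive bimodule map, and it is self-adjoint because we may exchange 1 and 2. It is cyclic, since

$$\Lambda(\zeta_1,\zeta_2,\zeta_3,\zeta_4)=\tau(\zeta_1^1\zeta_2^2\zeta_3^1\zeta_4^2).$$

Let $\mathbf j$ be a rearrangement of $\mathbf i$ in which $i_{k+1}$ precedes $i_k$. Let $\mathbf i'$ be $\mathbf i$ with these two entries exchanged. We claim

$$U_{\mathbf j}^*U_{\mathbf i}=U_{\mathbf j}^*U_{\mathbf i'}T_k .\tag{7}$$

Take $v=\zeta_1\otimes\dots\otimes\zeta_n$ with $\zeta_\nu\in N\xi N$. Then $U_{\mathbf i}v-U_{\mathbf i'}T_kv=AzB$. Here $A$ and $B$ are the monomials coming from the factors before and after the positions $k,k+1$, and

$$z=\big(U_{(i_k,i_{k+1})}-U_{(i_{k+1},i_k)}T\big)(\zeta_k\otimes\zeta_{k+1}).$$

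(We use that multiplication by $A$ and $B$ is continuous from $L^2$ to $L^p$ for $p<2$.) By the definition of $T$, the vector $z\in L^2(M_{\{i_k,i_{k+1}\}})$ is orthogonal to $K_{(i_{k+1},i_k)}$. If $y$ is one of the monomials spanning $K_{\mathbf j}$, then $A^*yB^*$ contains $\omega_{i_{k+1}}$ and $\omega_{i_k}$ once each, in this order. So (A) gives

$$\langle y,AzB\rangle=\langle A^*yB^*,z\rangle=0,$$

which is (7).

By iteration, $U_{\mathbf j}^*U_{\mathbf i}$ is the product of the $T_k$ along any shortest sequence of neighbouring transpositions leading from $\mathbf i$ to $\mathbf j$. For $\mathbf i=(1,2,3)$ and $\mathbf j=(3,2,1)$ there are two such sequences. Thus $T_1T_2T_1=T_2T_1T_2$, and we have a Yang–Baxter system.

*5) Identification of $t$.* Use the indices $1,2,\dots$ as letters, and let $\omega_w$ be the monomial belonging to a word $w$. Let $\mathbf i$ be the sequence of legs of $w$, and $I$ their set. We prove by induction that

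$$E_I(\omega_w)=U_{\mathbf i}[w].\tag{8}$$

If $x$ does not occur in $w$, then (A) gives $E_{I\cup\{x\}}(\omega_w)=E_I(\omega_w)$. Hence

$$E_{I\cup\{x\}}(\omega_x\omega_w)=\omega_xU_{\mathbf i}[w]=U_{(x,\mathbf i)}(\xi\otimes[w]).$$

Now let $x=i_m$, and let $\mathbf j$ be $\mathbf i$ without $x$. By (A), $E_{I\setminus\{x\}}(\omega_x\omega_w)$ lies in $K_{\mathbf j}$. For an elementary tensor $v$ we get from (7) and the induction hypothesis

$$\langle U_{\mathbf j}v,\omega_x\omega_w\rangle=\langle U_{(x,\mathbf j)}(\xi\otimes v),U_{\mathbf i}[w]\rangle=\langle v,L(\xi)^*T_1\cdots T_{m-1}[w]\rangle .$$

This proves (8). For a word without legs it gives $t(w)=\tau(\omega_w)=t_T(w)$. ♦

**Corollary 1.** *Let $x_1,x_2,\dots$ be self-adjoint elements of a tracial von Neumann algebra. Assume that their joint moments are invariant under all real orthogonal transformations of finitely many of them. Then these are the joint moments of the fields $\omega(e_1),\omega(e_2),\dots$ of a Yang–Baxter system.*

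**Proof.** By the invariant theory of the orthogonal groups, the moments have the form (1). Each $t(\mathcal V)$ is itself a moment, so it is bounded by $\|x_1\|^{2\#\mathcal V}$. ♦

The example studied in [BSp3] is $t_q(\mathcal V)=q^{\#\mathcal V-\#B(\mathcal V)}$, where $B(\mathcal V)$ is the set of connected components of $\mathcal V$. It shows that coefficients are really needed.

**Theorem 2.** *For $0<q\le1$, the function $t_q$ comes from a Yang–Baxter system with $N=\mathbf C$ if and only if $1/q$ is an integer.*

**Proof.** For $q=1/m$ take $\mathcal H=\mathbf C^m$ and $\xi=m^{-1/2}\sum e_i$, and let $T$ be the projection onto the span of the $e_i\otimes e_i$.

Conversely, let $N=\mathbf C$ and put $A=L(\xi)^*TL(\xi)=A^*$. Cyclicity gives

$$R(\zeta)^*TL(\xi)\xi=AJ\zeta,\qquad\langle\xi,R(\zeta)^*TL(\xi)\kappa\rangle=\langle\zeta,A\kappa\rangle .$$

As in (4) we obtain $\langle\zeta_1\otimes\zeta_2,[xabx]\rangle=\langle\zeta_1,A^2J\zeta_2\rangle$. So $[xabx]$ is the Hilbert–Schmidt kernel of $A^2$. Consider

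$$w_n=(x_1a_1a_2x_1)(x_2a_2a_3x_2)\cdots(x_na_na_{n+1}x_n).$$

Reading from the right, each further bracket acts as $A^2\otimes1$. Hence $[w_n]$ is the kernel of $A^{2n}$. The partition $w_n^*w_n$ is connected and has $4n$ pairs, so (2) gives $\operatorname{Tr}(A/q)^{4n}=1/q$ for all $n$. Letting $n\to\infty$, we see that $1/q$ is the multiplicity of the eigenvalue 1 of $(A/q)^4$. ♦

## 4. A new example on the full Fock space

**Definition.** A tracial normalized function $t$ is of *Fock type* if, for every $k$, $\Theta(a_1\cdots a_k)$ is equivalent to a linear combination of rearrangements of $a_1\cdots a_k$.

**Remark.** This is the tracial case of the extension procedure in [BSp3, Sect. 2]. There one takes positive definite functions $\phi_n$ on $S_n$, with $\phi_0=\phi_1=1$, and gives the full Fock space the scalar product

$$\langle f_1\otimes\dots\otimes f_n,\,g_1\otimes\dots\otimes g_m\rangle=\delta_{nm}\sum_{\pi\in S_n}\phi_n(\pi)\prod_i\langle f_i,g_{\pi(i)}\rangle .$$

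The fields are $c^*(f)+c(f)$, where $c^*(f)$ is left tensor multiplication and $c(f)$ is its adjoint. Suppose that the vacuum state is a trace $\rho_t$. For orthonormal letters, $c(x)$ lowers the multiplicity of $x$ in a tensor by one. Map a word to a vector by applying $c^*$ at the rightmost occurrence of each letter and $c$ at the other one. This map is isometric on $W_I$, and its values are combinations of rearrangements of the legs. So $t$ is normalized and of Fock type.

Conversely, the Fock representation of [GM] is built from the spaces $W_{\{1,\dots,n\}}$. For $t$ of Fock type it is spanned by the vectors $c^*(f_1)\cdots c^*(f_n)\Omega$, by Lemma 1 v). So it is of the above form.

Two kinds of examples are known. The first is $\hat t_q$, with $\Theta(a_1\cdots a_k)\equiv q^ka_1\cdots a_k$.

The second is Green's parastatistics [Grn]. Let $\Gamma_1,\dots,\Gamma_m$ be anticommuting self-adjoint unitaries, with the canonical trace, and put

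$$\omega(f)=m^{-1/2}\sum_{i=1}^mg_i(f)\Gamma_i .$$

The corresponding function $t_m^+$ describes parabosons of order $m$. It is the average, over all colourings of the pairs with $m$ colours, of $(-1)^{\nu}$, where $\nu$ counts the crossings between different colours. A pair with exactly one crossing contributes the factor $2/m-1$, and anticommutators of fields are central. Thus

$$\Theta(a)\equiv(2/m-1)\,a,\qquad\Theta(ab+ba)\equiv ab+ba .$$

By (12) below, $t_m^+$ is of Fock type. The parafermions are given by $t_m^-:=\hat t_{-1}\cdot t_m^+$.

There is a third kind. For $-1\le\beta\le1$, put $\check t_\beta(\mathcal V)=0$ unless every pair of $\mathcal V$ joins an odd and an even position. In that case put

$$\check t_\beta(\mathcal V):=\beta^{\,\#\{(k,l),(k',l')\in\mathcal V\ \mid\ k<k'<l<l',\ k'-k\text{ even}\}} .$$

Such a $\mathcal V$ consists of the pairs $\{2i-1,2\sigma(i)\}$ for a permutation $\sigma$, and the exponent is Corteel's crossing number of $\sigma$ [Cor].

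**Theorem 3.** *For $-1\le\beta\le1$ the function $\check t_\beta$ is tracial and of Fock type.*

**Proof.** Let $\mathcal F=\bigoplus\mathcal F^n$ be the Fock space of $\hat t_\beta$, with number operator $\mathbf n$ and with left and right annihilation operators $c,c'$. By (3),

$$[c(f),c'^*(g)]=[c'(g),c^*(f)]=\langle f,g\rangle\beta^{\mathbf n}.$$

On $\mathcal F\otimes\mathcal F$ consider the flip $\Sigma$ and the operators

$$Z(f)=c^*(f)\otimes1+1\otimes c(f),\qquad Y(g)=c'^*(g)\otimes1+1\otimes c'(g).$$

We have $\Sigma Z\Sigma=Z^*$ and $\Sigma Y\Sigma=Y^*$, and

$$[Z(f),Y(g)]=0,\qquad[Z(f),Y(g)^*]=\langle f,g\rangle(1\otimes\beta^{\mathbf n}-\beta^{\mathbf n}\otimes1).$$

Put $\mathcal G_\varepsilon=\bigoplus_n\mathcal F^{n+\varepsilon}\otimes\mathcal F^n$ for $\varepsilon=0,1$. The operators $\omega(f):=Z(f)\Sigma$ are symmetric and map $\mathcal G_\varepsilon$ to $\mathcal G_{1-\varepsilon}$. A product of $2r$ of them equals $Z(f_1)Z(f_2)^*\cdots Z(f_{2r-1})Z(f_{2r})^*$. In its vacuum expectation, the pairs (even, odd) are contracted in the first tensor factor and the pairs (odd, even) in the second. This gives (1) with $t=\check t_\beta$.

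Define symmetric operators $\omega'(g)$ as $Y(g)$ on $\mathcal G_0$ and as $Y(g)^*$ on $\mathcal G_1$. The commutator $[\omega(f),\omega'(g)]$ equals $[Z(f),Y(g)^*]\Sigma$ on $\mathcal G_0$ and $[Z(f),Y(g)]\Sigma$ on $\mathcal G_1$. Both vanish. Since $\omega$ and $\omega'$ agree on the vacuum, (5) shows that the state is a trace.

Finally, the map

$$f_1\otimes\dots\otimes f_n\mapsto(f_1\otimes f_3\otimes\cdots)\otimes(f_2\otimes f_4\otimes\cdots)$$

identifies $\mathcal G_0\oplus\mathcal G_1$ with the full Fock space, equipped with a new scalar product. Left tensor multiplication by $f$ becomes $(c^*(f)\otimes1)\Sigma$, and $\omega(f)$ is the sum of this operator and its adjoint. So the Remark applies. ♦

Note that $\check t_0=\hat t_0$ is the free case. The classification below will show that $\check t_{\pm1}=t_2^\pm$. A different interpolation between parabosons and parafermions, by a deformed Green ansatz, was considered in [MMP].

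## 5. Classification of the Brownian motions of Fock type

**Theorem 4.** *The functions of Fock type are exactly*

$$\hat t_q\quad(-1\le q\le1),\qquad\check t_\beta\quad(-1\le\beta\le1),\qquad t_m^+,\ t_m^-\quad(m\in\mathbf N).$$

**Proof.** Let $t$ be of Fock type and put $q=t(abab)$, which is real. If $q=\pm1$, then $ab\equiv\pm ba$ and $t=\hat t_{\pm1}$. So let $|q|<1$. Then $ab$ and $ba$ are independent, and

$$\Theta(a)\equiv qa,\qquad\Theta(ab)\equiv\alpha\,ab+\beta\,ba .\tag{9}$$

For $s=\pm1$, the vector $ab+s\,ba$ has the eigenvalue $\theta_s=\alpha+s\beta$. So $\alpha$ and $\beta$ are real. Lemma 1 iv) and (9) give

$$\alpha=q^2-q\beta,\qquad t(abcabc)=\alpha q+\beta=q^3+\beta(1-q^2).$$

We shall use the following *sign symmetry*. By Theorem 1, $\hat t_{-1}\cdot t$ is tracial. We have $\hat t_{-1}(u^*v)=\varepsilon(u)\varepsilon(v)$, where the sign $\varepsilon(u)$ is defined by $u\equiv\varepsilon(u)a_1\cdots a_k$ for fermions. So $\hat t_{-1}\cdot t$ is again of Fock type, and the coefficient of a rearrangement $\pi$ in $\Theta(a_1\cdots a_k)$ is multiplied by $(-1)^k\operatorname{sgn}\pi$. In particular, $(q,\alpha,\beta)$ becomes $(-q,\alpha,-\beta)$.

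We also need an identity which comes from two overlapping pairs. Applying (9) to the letter $x$ in $yUx\,y\,c\,x$ gives

$$\Theta(Ux)\,c\,x\equiv\alpha\,\Theta(U)c+\beta\,\Theta(Uc).\tag{10}$$

*1) The cases $\beta=0$, $q=0$ and $\beta=q/2$.* Put $\delta(a,b)=ba-q\,ab$. From (9) we get

$$a\,\delta(a,b)\equiv0,\qquad\delta(a,b)^*\delta(a,b)\equiv1-q^2,\qquad\delta(a,b)^*\,x\,ab\equiv\beta(1-q^2)\,x .$$

Let $F$ be a set of disjoint pairs $\{i,i+1\}\subset\{1,\dots,k\}$. Let $\delta_F$ arise from $a_1\cdots a_k$ by replacing $a_ia_{i+1}$ with $\delta(a_i,a_{i+1})$ for each pair in $F$. Cancelling from the middle outwards, we find that the $\delta_F$ are orthogonal, with

$$\|\delta_F\|^2=(1-q^2)^{\#F},\qquad\langle\delta_F,\Theta(a_1\cdots a_k)\rangle=q^{k-2\#F}\big(\beta(1-q^2)\big)^{\#F}.$$

So the orthogonal projection of $\Theta(a_1\cdots a_k)$ onto their span is

$$D_k=\sum_Fq^{k-2\#F}\beta^{\#F}\delta_F .\tag{11}$$

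The numbers $\mu_k=\|D_k\|^2$ satisfy

$$\mu_k=q^2\mu_{k-1}+\beta^2(1-q^2)\mu_{k-2}.$$

By Lemma 1 iv) and (9), the numbers $\nu_k=\|\Theta(a_1\cdots a_k)\|^2$ satisfy

$$\nu_k=2\alpha\nu_{k-1}+(\beta^2-\alpha^2)\nu_{k-2}.$$

Both sequences begin with $1,q^2$. If $q=0$ or $\beta=q/2$, the two recursions coincide. If $\beta=0$, both sequences are $q^{2k}$. In all three cases we conclude that $\Theta(a_1\cdots a_k)\equiv D_k$ for all $k$. By Lemma 1 v), $t$ is then determined by $(q,\beta)$.

Hence $t=\hat t_q$ if $\beta=0$. If $q=0$, then $|\beta|=|t(abcabc)|\le1$, and $t=\check t_\beta$ because this function has the same parameters. From now on we assume $q\beta\ne0$.

*2) The cases $\theta_+=1$ and $\theta_-=1$.* By the sign symmetry we may assume $\theta_+=1$. For $z=ab+ba$ we have

$$\|xz-zx\|^2=2\|z\|^2-2\langle z,\Theta(z)\rangle=0 .$$

So an anticommutator commutes with all other letters. Since $(xa+ax)x\equiv(1+q)a$, this gives

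$$\Theta(aU)\equiv(1+q)\,Ua-a\,\Theta(U).\tag{12}$$

We have used only $\Theta(a)\equiv qa$ and $\Theta(z)\equiv z$. By (12), $t$ is determined by $q$.

It remains to see that the order is an integer, a fact which goes back to Greenberg and Messiah [GrM]. Let $A_k$ be the alternating sum of the rearrangements of $a_1\cdots a_k$. By (12),

$$\Theta(A_k)\equiv(-1)^k\big(1-k(1+q)\big)A_k .$$

Sorting the terms of $A_n$ by the position of $a_n$, we get

$$\|A_n\|^2=n\langle A_{n-1}a_n,A_n\rangle=n\|A_{n-1}\|^2\sum_{k=0}^{n-1}\big(1-k(1+q)\big)=n^2\Big(1-\frac{(n-1)(1+q)}2\Big)\|A_{n-1}\|^2 .$$

Positivity forces $2/(1+q)$ to be an integer $m$, and then $t=t_m^+$.

From now on we assume also $\theta_+\ne1$ and $\theta_-\ne1$, and we derive a contradiction.

*3) Three legs.* All values of $t$ on partitions with at most four pairs are real. Indeed, each of these partitions can be reduced by rotations and (9), except for $abcdabcd$, which is its own reversal. So the coefficients of $\Theta(abc)$ can be chosen real. Averaging with the reversed relation, we may write

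$$\Theta(abc)\equiv\gamma_0\,abc+\gamma_1(bac+acb)+\gamma_2(bca+cab)+\gamma_3\,cba .$$

Fix $s=\pm1$, write $\theta=\theta_s$, and put

$$v_0=(ab+s\,ba)c,\qquad v_1=acb+s\,bca,\qquad v_2=c(ab+s\,ba).$$

Then $\Theta(v_0)\equiv u_0v_0+u_1v_1+u_2v_2$ with $u_j=u_j^s=\gamma_j+s\gamma_{j+1}$. Multiplying by $c$ on the right gives

$$u_0+qu_1+\theta u_2=q\theta .\tag{13}$$

Next, (9) gives $b\,\Theta(abc)\equiv\alpha\Theta(ac)+q\beta\,ac$. Inserting the expansion of $\Theta(abc)$ and comparing coefficients, we get

$$q(u_0-su_1+u_2)+(1+\theta)u_1=\alpha\theta+q\beta .$$

We subtract $q$ times (13) and divide by $s-q$. The result is

$$(s+\beta)u_1=q(s+q-\beta)(\beta-u_2).\tag{14}$$

Finally, (10) with $U=ab+s\,ba$ reads

$$qu_0v_0+u_1(\alpha v_0+\beta v_1)+u_2\Theta(v_0)\equiv\alpha\theta v_0+\beta\Theta(v_0).$$

Therefore

$$u_2(u_2-\beta)\,v_2+u_1u_2\,v_1\quad\text{is equivalent to a multiple of }v_0 .\tag{15}$$

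The Gram matrix of $v_0,v_1,v_2$ is

$$2(1+sq)\begin{pmatrix}1&q&\theta\\ q&1-sq+\theta&q\\ \theta&q&1\end{pmatrix}.$$

The matrix in brackets has the eigenvectors $(1,0,-1)$, $(1,-2s,1)$ and $(1,s,1)$, with the eigenvalues

$$1-\theta_s,\qquad\frac{1-sq}{1+sq}\,(1-\theta_{-s}),\qquad1+sq+\theta_s .\tag{16}$$

The first two are not zero. If the third is zero, we add a multiple of the null vector $v_0+sv_1+v_2$ to the expansion of $\Theta(abc)$ so as to make $u_2^s=0$. This preserves its form and does not affect the $u_j^{-s}$. Otherwise the $v_j$ are independent and (15) applies. So for each $s$ we may assume one of the following:

$$\text{(I)}\quad u_2^s=0,\qquad\qquad\text{(II)}\quad u_2^s=\beta\ \text{ and }\ u_1^s=0 .$$

If (II) holds for both signs, then $\gamma_2=\beta$ and $\gamma_1=\gamma_2=0$, contrary to $\beta\ne0$.

Suppose that (I) holds for both signs. Then $\gamma_2=\gamma_3=0$, and (14) gives $\gamma_1=q\beta$ and $\beta=q/2$. By step 1), $\Theta(abc)\equiv\frac{q^2}2(bac+acb)$, and $\Theta(abcd)\equiv D_4$. The eigenvalues (16) are now all positive, the third being $(1+sq)(1+sq/2)$. The two triples for $s=\pm1$ are orthogonal to each other. Hence the six rearrangements of three letters are independent.

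We evaluate $y\,x\,bc\,y\,d\,x$ in two ways. Removing $y$ first gives $\frac{q^2}2\big(b\,\Theta(cd)+\Theta(cbd)\big)$, in which $cdb$ has the coefficient $q^4/4$. Removing $x$ first gives $y\,\Theta(bcyd)$. By (11), $\Theta(bcyd)$ is a combination of $bcyd$, $cbyd$, $bycd$, $bcdy$ and $cbdy$. Only the last word, which has coefficient $q^2/4$, contributes to $cdb$, and we get $q^4/8$. This contradicts $q\ne0$.

The sign symmetry exchanges the roles of $s=1$ and $s=-1$. So there remains only the case in which (I) holds for $s=1$ and (II) for $s=-1$.

*4) Four legs.* In this case $u_1^+=\beta$. With $p=1/(1+q)$, equation (14) for $s=1$ gives

$$\beta=q-p=p(q^2+q-1),\qquad\alpha=qp,\qquad\theta_-=1-q .$$

For $z=ab+ba$ and $z'=cd-dc$ we get from (13) and by reversal

$$\Theta(zx)\equiv q\alpha\,zx+\beta(axb+bxa),\qquad\Theta(yz')\equiv p\theta_-\,yz'+\beta\,z'y .\tag{17}$$

We evaluate $y\,z\,x\,y\,z'x$ in two ways. Removing $y$ first gives

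$$(q\alpha+p\beta)\theta_-\,zz'+\beta^2(az'b+bz'a).$$

Removing $x$ first gives $p\theta_-\theta_+\,zz'+\beta\,\Theta(zz')$. Since $q\alpha+p\beta-p\theta_+=\alpha\beta$, we find

$$\Theta(zz')\equiv\alpha(1-q)\,zz'+\beta(az'b+bz'a).\tag{18}$$

Let $A$ be the sum of the six rearrangements of $abc$. For $j=0,\dots,3$, let $V_j$ be the sum of the six rearrangements of $abcd$ in which $d$ is followed by exactly $j$ letters. Then $V_j^*=V_{3-j}$. By (9) and (17), the sum of all rearrangements of $j$ letters is an eigenvector of $\Theta$, with eigenvalue

$$\vartheta_0=1,\qquad\vartheta_1=q,\qquad\vartheta_2=\theta_+=1+2\beta-q,\qquad\vartheta_3=q\alpha+\beta=2q-1 .$$

We have $\|A\|^2=12q(q+2)\ne0$. Put $G_{ij}=\langle V_i,V_j\rangle/\|A\|^2$. This matrix is real and symmetric, and $G_{ij}=G_{3-i,3-j}$. Moreover $G_{0j}=\vartheta_j$, since $V_jd\equiv\vartheta_jA$. All row sums are equal, because $\sum_jV_j$ is invariant under renaming the letters. Hence

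$$G_{01}+G_{02}=1+2\beta,\qquad G_{11}+G_{12}=2q .$$

By the Fock property and symmetrization we can write $\Theta(V_0)\equiv\sum_j\lambda_jV_j$. We have $\langle V_j,\Theta(V_0)\rangle=t(yA\,d\,y\,V_j^*)$. For $j\le2$ we can remove $d$ from this word by (9) and (17). This gives

$$\sum_iG_{0i}\lambda_i=q\vartheta_3,\qquad\sum_iG_{1i}\lambda_i=\alpha\vartheta_3+\beta\vartheta_2,\qquad\sum_iG_{2i}\lambda_i=q\alpha\vartheta_3+\beta\vartheta_2 .\tag{19}$$

Symmetrizing (18) over $a,b,c$ yields

$$\Theta(V_0-V_1)\equiv\alpha(1-q)(V_0-V_1)+\beta(V_1-V_2).$$

Adding the reversed relation, we see that $X=V_0-V_1-V_2+V_3$ is an eigenvector of $\Theta$ with eigenvalue $\alpha(1-q)$. The numbers $\langle X,V_j\rangle/\|A\|^2$ equal $(1-q)p$ times $1,-1,-1,1$. So pairing $\Theta(V_0)$ with $X$ gives

$$(\lambda_0+\lambda_3)-(\lambda_1+\lambda_2)=\alpha(1-q).\tag{20}$$

We add the last two equations of (19) and insert (20). Using the identities $q\vartheta_3-\alpha(1-q)=2q\beta$ and $1+2\beta-\alpha(1-q)=3q-1$, we obtain

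$$(1+2q+2\beta)(\lambda_1+\lambda_2)=2\beta(3q-1).\tag{21}$$

On the other hand, (10) with $U=A$ and with $d$ in place of $c$, together with (9) and (17), shows that

$$(\lambda_3-\beta)\,\Theta(V_0)+\beta(\lambda_1+\lambda_2)V_1\quad\text{is equivalent to a multiple of }V_0 .\tag{22}$$

Suppose that $\lambda_3\ne\beta$. Then $\Theta(V_0)$ lies in the span of $V_0$ and $V_1$, so we may choose the expansion anew with $\lambda_2=\lambda_3=0$. The first equation of (19) and (20) give $\lambda_1=2\alpha\beta$. Now (21) becomes $\alpha(1+2q+2\beta)=3q-1$, that is,

$$(q-1)(q^2+q-1)=0 .$$

This contradicts $q<1$ and $\beta\ne0$.

So $\lambda_3=\beta$. The vectors $V_0$ and $V_1$ are independent. Indeed, $V_1-qV_0$ is orthogonal to $V_0$, while its scalar product with $V_1+V_2$ is $q(1-2\beta)\|A\|^2$, and $\beta=q-p<1/2$. Hence (22) gives $\lambda_1+\lambda_2=0$, and (21) gives $q=1/3$. Then

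$$\alpha=\tfrac14,\qquad\beta=-\tfrac5{12},\qquad\vartheta_2=-\tfrac16,\qquad\vartheta_3=-\tfrac13 .$$

Equation (20) and the first two equations of (19) yield in turn $\lambda_0=7/12$, $\lambda_1=-5/3$ and $G_{11}-G_{12}=1/6$. The Gram matrix of $V_0-V_3$ and $V_1-V_2$ is therefore

$$2\|A\|^2\begin{pmatrix}4/3&1/2\\1/2&1/6\end{pmatrix}.$$

Its determinant is negative. This contradiction completes the proof. ♦

**Remark.** The Fock property was used only for $k\le4$. So it holds for all $k$ as soon as it holds for these.

**Corollary 2.** *Up to reparametrization, $q\mapsto\hat t_q$ is the only injective, pointwise continuous path of functions of Fock type from the fermionic to the bosonic relations.*

**Proof.** Along such a path, $q=t(abab)$ takes all values in $[-1,1]$. By Theorem 4, for all but countably many $q$ the only function with this value is $\hat t_q$. The image of the path is closed, so it contains the arc of all $\hat t_q$. An arc which contains another arc with the same end points is equal to it. ♦

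## 6. Connection with random matrices

We now drop the Fock property. The word $xyabyxba$ consists of two parallel pairs crossing two other parallel pairs. It plays the role of the 4-cycle in the theory of quasi-random graphs [CGW].

**Theorem 5.** *Let $t$ be tracial and normalized, and put $q=t(abab)$. Then*

$$t(xyabyxba)\ge q^4,$$

*with equality if and only if $t=\hat t_q$. In particular, $t$ is the free Brownian motion if and only if $t(xyabyxba)=0$.*

**Proof.** By Lemma 1 iv) and the Cauchy–Schwarz inequality,

$$t(xyabyxba)=\|\Theta(ab)\|^2\ge\langle ab,\Theta(ab)\rangle^2=\|\Theta(a)\|^4\ge\langle a,\Theta(a)\rangle^4=q^4 .$$

For $\hat t_q$ we have equality. Conversely, equality forces $\Theta(a)\equiv qa$ and $\Theta(ab)\equiv q^2ab$. Lemma 1 iv) then gives, for every $k$,

$$\|\Theta(a_1\cdots a_k)\|^2=q^{2k},\qquad\langle a_1\cdots a_k,\Theta(a_1\cdots a_k)\rangle=q^k .$$

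Hence $\Theta(a_1\cdots a_k)\equiv q^ka_1\cdots a_k$, and $t=\hat t_q$ by Lemma 1 v). ♦

Convergence to $q$-Gaussians is known for several special matrix models, see for example [Śni, PS]. Sufficient conditions for asymptotic freeness, with much stronger conclusions about norms, are given in [BBH]. For convergence of moments we get a criterion which is both necessary and sufficient.

**Corollary 3.** *For each $n$, let $A_i=A_i^{(n)}$ be finitely many self-adjoint matrices with $\sum_iA_i^2=1$. Put $X_j^{(n)}=\sum_ig_{ij}A_i$, with independent standard Gaussian variables $g_{ij}$, and let $\operatorname{tr}$ be the normalized trace. The joint moments of $X_1^{(n)},X_2^{(n)},\dots$ with respect to $\mathbf E\operatorname{tr}$ converge to those of a $q$-Gaussian family if and only if*

$$\sum_{i,j}\operatorname{tr}(A_iA_jA_iA_j)\to q\qquad\text{and}\qquad\sum_{i,j,k,l}\operatorname{tr}(A_iA_jA_kA_lA_jA_iA_lA_k)\to q^4 .$$

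**Proof.** By Wick's formula the moments have the form (1), with a tracial normalized function $t^{(n)}$. The two sums are $t^{(n)}(abab)$ and $t^{(n)}(xyabyxba)$, so the conditions are necessary. By Lemma 1 iii), the tracial normalized functions form a compact set for pointwise convergence. If the two conditions hold, then every limit point of the $t^{(n)}$ equals $\hat t_q$ by Theorem 5. ♦
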